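\documentclass{amsart}

\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand{\rd}{\R^d}
\newcommand{\sph}{S^{d-1}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\intr}{\operatorname{Int}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Normal cycles and the kinematic formula]{Legendrian cycles as normal cycles, and the smoothness needed for the kinematic formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge3$, the Euler characteristics of almost all halfspace sections of a compact domain in $\rd$ can be prescribed by an arbitrary measurable function, subject only to the obvious condition at infinity. The boundary can be taken of class $C^{1,\alpha}$ for all $\alpha<1-2/d$. Hence every compactly supported Legendrian cycle is a normal cycle. Moreover, a normal cycle does not determine its set, and its existence neither implies the kinematic formula nor is preserved by diffeomorphisms. The exponent is optimal: the principal kinematic formula holds for all pairs of $C^{1,\alpha}$ domains if and only if $\alpha>1-2/d$.
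\end{abstract}

\maketitle

\section{Introduction}
The curvature integrals of a smooth domain in $\rd$ are values of a single current, its normal cycle. By Morse theory, this current also records the Euler characteristic of the intersection of the domain with almost every halfspace.

Fu \cite{Fu89,Fu94} proved that at most one compactly supported Legendrian cycle has the latter property, which has since served as the definition of the normal cycle of a general compact set. Existence is known, among others, for sets with positive reach \cite{Z86}, subanalytic sets \cite{Fu94}, Lipschitz manifolds of bounded curvature \cite{RZ05} and WDC sets \cite{PR13}. Recently, Cohen-Steiner and Commaret \cite{CC26} added suitable limits of smooth sets whose normal cycles have bounded mass. A Legendrian cycle has also been attached to $W^{2,d-1}$ domains \cite{SV24}.

Two general questions lie behind these results. Rataj and Z\"ahle \cite[Section~2]{RZ15} asked whether a Legendrian cycle is the normal cycle of some set, and gave a counterexample in the plane. Fu, Pokorn\'y and Rataj \cite[Introduction]{FPR17} asked for the minimal smoothness which ensures the principal kinematic formula. The classes of sets for which it is proved in \cite{Fe59,Fu94,FPR17} all have normal cycles of finite mass.

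This paper treats both questions in dimensions $d\geq3$. We show that any measurable integer-valued function of a halfspace, with the necessary behaviour at infinity, gives the Euler characteristics of almost all halfspace sections of a domain (Theorem~\ref{T-main}). The domain is of class $C^{1,\alpha}$ for all $\alpha<1-2/d$, and its topological type can be prescribed. In particular, \emph{every} compactly supported Legendrian cycle is a normal cycle, and there is a $C^1$ solid torus in $\R^3$ whose normal cycle is zero. This contrasts with the definable case, where the halfspace data (the Euler characteristic transform) determine the set \cite{Sch95,GLM18,CMT22}. We then prove that the principal kinematic formula holds for all $C^{1,\alpha}$ domains precisely when $\alpha>1-2/d$ (Theorem~\ref{T-kin}). No finiteness of curvature is assumed here. In $\R^3$, the threshold is $1/3$.

Our construction uses two classical ideas: Whitney's counterexample to Sard's theorem at low regularity \cite{Wh35}, and the iterated Venetian blinds by which Falconer \cite{Fa86} prescribed the projections of a set. In Section~\ref{S-tree} we build a surface whose tangent hyperplanes fill an open set, although the topology of almost every section changes only finitely often during the construction. Small bumps, described in Section~\ref{S-loc}, then adjust the Euler characteristics one unit at a time. The domain is assembled in Section~\ref{S-dom}, and Section~\ref{S-kin} deals with the kinematic formula.

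\section{Normal cycles and halfspace sections}\label{S-res}
For currents we follow \cite{Fe69}. Throughout,
$$d\geq3,\qquad n=d-1,\qquad \beta=1-\frac2d=\frac{n-1}{n+1}.$$
We write $H_{v,t}=\{y\in\rd:\, y\cdot v\le t\}$, and we measure sets of halfspaces (and of hyperplanes) by the product measure on $\sph\times\R$. The Euler characteristic $\chi$ refers to singular homology. It is defined for every compact Euclidean neighbourhood retract (ENR), including the empty set. A {\it domain} of class $C^1$, $C^{1,\alpha}$ or $C^\infty$ (smooth) is a nonempty compact set $\{\rho\le0\}$, where $\rho$ is a function of that class with regular value $0$. The letter $C$ stands for varying constants.

A {\it Legendrian cycle} is an integer-multiplicity rectifiable $n$-current $T$ in $\rd\times\sph$ which has no boundary and annihilates all multiples of the contact form $\theta=\nu\cdot dy$, $(y,\nu)\in\rd\times\sph$. We consider only cycles with compact support. With $\pi_0,\pi_1$ denoting the projections onto $\rd$ and $\sph$, put
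$$\Phi_T(v,t)=\langle T,\pi_1,-v\rangle(H_{v,t}\times\sph).$$
This function is integer-valued and locally integrable, since the masses of the slices are integrable in $v$. For some $R$, it vanishes for $t\le-R$ and equals a constant integer almost everywhere for $t\geq R$, see \cite[Theorem~4.1]{RZ15}.

\begin{definition}\label{D-NC}\rm
$T$ is the {\it normal cycle} of a compact set $A$, written $T=N_A$, if $\chi(A\cap H_{v,t})=\Phi_T(v,t)$ for almost all $(v,t)$.
\end{definition}

This is the formulation used in \cite{CC26}. Two side conditions appearing elsewhere are discussed in Remark~\ref{R-side}. Our main result reads as follows.

\begin{theorem}\label{T-main}
Let $D\subset\rd$ be a smooth domain, $R>0$, and let $\Phi:\sph\times\R\to\Z$ be measurable, with $\Phi=0$ for $t\le-R$ and $\Phi=\chi(D)$ for $t\ge R$. Then there is a domain $A\subset\{|y|>R\}$, of class $C^{1,\alpha}$ for every $\alpha<1-2/d$ and $C^1$-diffeomorphic to $D$, such that for almost all $(v,t)$ the set $A\cap H_{v,t}$ is an ENR and
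$$\chi(A\cap H_{v,t})=\Phi(v,t).$$
\end{theorem}

Every integer is the Euler characteristic of a smooth domain, so we may take $\Phi=\Phi_T$.

\begin{corollary}\label{C-all}
Every compactly supported Legendrian cycle in $\rd$, $d\ge3$, is the normal cycle of a domain of class $C^{1,\alpha}$ for all $\alpha<1-2/d$.
\end{corollary}

\begin{remark}\label{R-side}\rm
In \cite{PR13,RZ15} it is required in addition that almost no halfspace touches $\spt T$. This is a condition on $T$ alone. In \cite{RZ15} it is also required that $\pi_0(\spt T)\subset\partial A$. This can be achieved, with a compact set in place of a domain, whenever $\pi_0(\spt T)$ lies in a compact subanalytic set $Y$ with empty interior: apply Theorem~\ref{T-main} to $\Phi_T-\chi(Y\cap\,\cdot\,)$ with large $R$, and take the disjoint union $Y\cup A$. In particular, the sum of the normal cycles of two adjacent segments, which is the planar counterexample of \cite[Example~2.4]{RZ15}, is a normal cycle in this stricter sense when formed in $\R^3$.
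\end{remark}

\subsection*{Kinematic formula}
Let $V_k$ be the $k$th total curvature (intrinsic volume). Thus $V_d$ is the volume and, for $k<d$, $V_k$ is the value of the normal cycle at the Lipschitz-Killing form $\varphi_k$. For smooth domains $A,B$, the Crofton formula and the principal kinematic formula state that
\begin{align}
\int\chi(A\cap E)\,dE&=c_{d,k}V_k(A),\label{crofton}\\
\int\chi(A\cap\gamma B)\,d\gamma&=\sum_{k=0}^dc_{d,k}V_k(A)V_{d-k}(B),\label{pkf}
\end{align}
see \cite{Fe59}. Here $E$ runs through the $(d-k)$-flats and $\gamma$ through the proper Euclidean motions, with the usual invariant measures. The constants are $c_{d,k}=k!\,\omega_k(d-k)!\,\omega_{d-k}/(d!\,\omega_d)$, where $\omega_k$ is the volume of the unit $k$-ball.

In the next statement all normal cycles are zero, so the side conditions of Remark~\ref{R-side} hold trivially.

\begin{corollary}\label{C-neg}
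\begin{enumerate}
\item[{\rm (i)}] There is a $C^1$ domain $A$, diffeomorphic to the product of a circle and an $n$-ball, with $N_A=0$.
\item[{\rm (ii)}] If $V_0(A),\dots,V_{d-1}(A)$ are computed from $N_A$, then \eqref{crofton} fails for lines and \eqref{pkf} fails for a segment $B$, although both integrals converge.
\item[{\rm (iii)}] There is a $C^1$ domain with normal cycle zero whose image under a smooth diffeomorphism of $\rd$ has no normal cycle.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $\Phi=0$. Almost every line is transversal to $\partial A$. By the Cauchy-Crofton formula for area, the two integrals in (ii) equal $c\,\Ha^n(\partial A)$ and $V_d(A)+c'\Ha^n(\partial A)$ with $c,c'>0$, whereas the right hand sides are $0$ and $V_d(A)$.

For (iii), let $\Phi$ be non-integrable and vanish unless $\frac12<t<1$. Realize $\Phi$ by a domain $A_1$, and $-\Phi$ by a domain $A_2$ outside a ball centred at the origin which contains $A_1$ in its interior. Then $N_{A_1\cup A_2}=0$. Some diffeomorphism maps this set onto $\frac12A_1\cup A_2$. The corresponding function $\Phi(v,2t)-\Phi(v,t)$ is not locally integrable, so it is not of the form $\Phi_T$.
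\end{proof}

Above the exponent $1-2/d$, classical integral geometry is restored.

\begin{theorem}\label{T-kin}
Let $0<\alpha\le1$.
\begin{enumerate}
\item[{\rm (i)}] Let $\alpha>1-2/d$ and let $A,B$ be $C^{1,\alpha}$ domains. Then the integrands in \eqref{crofton} and \eqref{pkf} are defined almost everywhere and are integrable. The normal cycles of the domains obtained by mollifying a defining function of $A$ converge weakly to a current $N^*_A$, possibly of infinite mass, which does not depend on the defining function. With $V_k(A)=N_A^*(\varphi_k)$ for $k<d$, and likewise for $B$, both formulas hold.
\item[{\rm (ii)}] If $\alpha\le1-2/d$, there are a $C^{1,\alpha}$ domain $A$ and a smooth convex body $B$ such that $\chi(A\cap\gamma B)$ is defined almost everywhere but is not integrable.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Part (i), applied to a body $B$ with a large flat face, shows that $\chi(A\cap H_{v,t})$ is locally integrable. So Theorem~\ref{T-main} is false for every $\alpha>1-2/d$. We do not decide whether it holds at $\alpha=1-2/d$, and we do not claim that this exponent is optimal in Corollary~\ref{C-all}.
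\end{remark}

\section{Local changes of a graph}\label{S-loc}
We write points of $\rd$ as $(x,z)$ with $x=(x_1,x')\in\R\times\R^{n-1}$. An affine function $\ell(x)=p\cdot x+s$ is identified with $(p,s)\in\R^{n+1}$, and $|S|$ is the Lebesgue measure of a set $S$ of such functions.

Let $g\in C^1_c(\R^n)$. We say that $\ell$ is {\it tangent} to $g$ if $g-\ell$ and its gradient have a common zero. For nonconstant $\ell$ not tangent to $g$, set
$$\lambda_g(\ell)=\chi(\{g\le\ell\})-1.$$
If $g$ is smooth, the tangent functions form a null set, and Morse theory gives
\begin{equation}\label{morse}
\lambda_g(\ell)=\sum_{x:\ \nabla g(x)=p,\ g(x)<\ell(x)}\sgn\det D^2g(x)\quad\text{for almost all }\ell.
\end{equation}
So $\lambda_g$ is additive for functions with disjoint supports. The sum over all $x$ with $\nabla g(x)=p$ is the degree of $\nabla g$ at $p\neq0$, which is zero. Hence $\lambda_{-g}(-\ell)=(-1)^d\lambda_g(\ell)$.

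\begin{lemma}\label{L-MV}
Let $P\subset\R^n$ be a rectangular box, $Q=P\times[-1,1]$, and $g\in C_c^1(\intr P)$ with $|g|<1$. Let $A,A'$ be $C^1$ domains which agree outside $Q$ and are given in $Q$ by $z\ge0$ and $z\ge g$, respectively. Assume that $\ell$ is nonconstant and that its graph is transversal to $\partial A$ and $\partial A'$. Then $\chi(A'\cap H)-\chi(A\cap H)$ equals $\lambda_g(\ell)$ for $H=\{z\le\ell\}$, and $0$ for $H=\{z\ge\ell\}$.
\end{lemma}

\begin{proof}
Cover both sections by $\intr Q$ and the complement of a slightly smaller box. The Mayer-Vietoris sequence shows that the difference depends only on the parts in $\intr Q$. It can therefore be computed for the sets $\{z\ge0\}$ and $\{z\ge g\}$. Their intersections with $\{z\le\ell\}$ are homotopy equivalent to $\{0\le\ell\}$ and $\{g\le\ell\}$, and their intersections with $\{z\ge\ell\}$ are contractible.
\end{proof}

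Let $O\subset\R^n$ be open and $g\in C_c^\infty(O)$, $|g|<1$. We call $S\subset\R^{n+1}$ an {\it exceptional set} for $g$ (in $O$) if there is a piecewise linear path $(g_\tau)$ from $0$ to $g$ in $C_c^\infty(O)$, with $|g_\tau|<1$, such that $S$ contains all functions tangent to any $g_\tau$. For two functions in disjoint open sets, the union of their exceptional sets is exceptional for the sum.

\begin{lemma}\label{L-iso}
If $\ell$ is outside an exceptional set for $g$, then some diffeomorphism of $\rd$ with compact support in $O\times(-1,1)$ maps $\{z\ge0\}$ onto $\{z\ge g\}$ and preserves both halfspaces bounded by the graph of $\ell$.
\end{lemma}

\begin{proof}
On each segment of the path we need a vector field $X_\tau$ with $X_\tau(z-g_\tau)=\partial_\tau g_\tau$ on the graph of $g_\tau$ and $X_\tau(z-\ell)=0$ on the graph of $\ell$. The two differentials are independent where the graphs meet, so these linear conditions can be solved locally. Outside a compact subset of $O\times(-1,1)$ they are solved by $0$. Glue the solutions by a partition of unity and take the flow.
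\end{proof}

The next lemma changes the Euler characteristic by one on a small set of halfspaces, with side effects on a much smaller set. It needs $n\ge2$.

\begin{lemma}\label{L-bump}
Let $O\subset\R^n$ be open and let $U\subset\R^{n+1}$ be an open set containing a nonconstant function with a zero in $O$. Let $\sigma=\pm1$ and $\eta>0$. Then there are $g\in C^\infty_c(O)$ with $|g|<1$, a nonempty bounded open set $\Pi\subset U$ with $|\partial\Pi|=0$, and a compact set $Z$ with $|Z|\le\eta|\Pi|$, such that $U\cup Z$ is exceptional for $g$ and
$$\lambda_g=\sigma{\bf 1}_\Pi\quad\text{almost everywhere outside }Z.$$
\end{lemma}

\begin{proof}
After an affine change of $x$ and shrinking $U$, we may assume that $0\in O$, that the given function is $x_2$, and that $U=\{|p-e_2|<r_0,\ |s|<r_0\}$. Replacing $g$ by $cg(\cdot/c)$, $0<c<1$, acts on affine functions by $(p,s)\mapsto(p,cs)$, which maps $U$ into itself and preserves ratios of measures. So we may ignore the restrictions on the support and size of $g$ and of the path.

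Choose signs $\sigma_2,\dots,\sigma_n$ with product $\sigma$ and put $q(x')=\frac12\sum_{j\ge2}\sigma_jx_j^2$. For small $r\in(0,1)$ let $\psi(x_1)=\exp(-r^2/(r^2-x_1^2))$ on $(-r,r)$, extended by zero. Then $\psi'$ takes each value $c$ with $0<|c|<\max|\psi'|$ exactly twice, with opposite signs of $\psi''$. Let $\rho\ge0$ be a nonzero smooth function on $\R^{n-1}$ supported in $\{|y|\le r\}$. If its $C^2$ norm is small, the map
$$(x_1,y)\mapsto(x_1,x'),\qquad x'=\nabla q(y)-\psi(x_1)\nabla\rho(y),$$
is a diffeomorphism of $\R^n$. Define $u(x)=y\cdot x'-q(y)+\psi(x_1)\rho(y)$. Differentiation gives
$$\nabla u(x)=(\psi'(x_1)\rho(y),\,y).$$
The function $w=u-q(x')$ is supported in $N=\{|x_1|\le r,\ |x'|\le r\}$ and tends to $0$ in $C^1$ as $\rho\to0$ in $C^2$.

Fix $F\in C_c^\infty(\R^{n-1})$ equal to $x_2+q(x')$ for $|x'|\le1$, and $\zeta\in C^\infty_c(\R)$ equal to $1$ on $[-1,1]$. For $M\ge1$ put
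$$g_0(x)=\zeta(x_1/M)F(x'),\qquad g=g_0+w.$$
All functions tangent to $\tau g_0$, $0\le\tau\le1$, lie in
$$Z=\{|p_1|\le C/M,\ |p|\le C,\ |s|\le C\},$$
with $C$ independent of $M$, and $\lambda_{g_0}=0$ almost everywhere outside $Z$ by \eqref{morse}. If first $r$ and then $\rho$ are chosen small, the functions tangent to $g_0+\tau w$ at points of $N$ lie in $U$. Hence $U\cup Z$ is exceptional for $g$.

Let $p_1\ne0$ and write $p-e_2=(p_1,y)$. No point of $N$ satisfies $\nabla g_0=p$. The points of $N$ with $\nabla g=p$ correspond to the critical points of
$$k(x_1)=\psi(x_1)\rho(y)-p_1x_1-q(y),$$
and at these points $g-p\cdot x=k$ and $\sgn\det D^2g=\sigma\sgn k''$. For almost all $p$ there are either no critical points or two nondegenerate ones, a local minimum and a local maximum with a larger value. Let $\Pi$ consist of all $(p,s)$ for which the second case occurs and $s$ lies strictly between the two critical values. By \eqref{morse}, $\lambda_g=\lambda_{g_0}+\sigma{\bf 1}_\Pi$ almost everywhere.

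The set $\Pi$ is open and nonempty, and it lies in $U$ because $U$ is convex. Its boundary consists of functions tangent to $g$ and of functions with $p_1=0$, so it is null. As $\Pi$ does not depend on $M$, we have $|Z|\le\eta|\Pi|$ for large $M$.
\end{proof}

\section{A tree of facets}\label{S-tree}
Fix $W\ge2$; its value will be chosen in Lemma~\ref{L-cap}. In this section $C$ depends only on $n$ and $W$. Put $L=4W$ and
$$P=[-L,L]\times[-\tfrac14,\tfrac14]^{n-1},\qquad \Lambda=[1,W]^n\times[-W,W],$$
$$O=\{x\in\intr P:\ x_2>\tfrac18\}.$$
Every $\ell\in\Lambda$ has a zero in $O$.

A {\it node} is an affine coordinate system on $\rd$, obtained from the given one by an affine change of $x$, a positive scaling of $z$ and the addition of an affine function of $x$ to $z$. We denote a node and its {\it box}, which is $P\times[-1,1]$ in its coordinates, by the same letter $Q$. The {\it cell} $\Lambda_Q$ is the set of affine functions whose graphs are represented by elements of $\Lambda$ in these coordinates.

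\subsection*{One step}
Let $\mu\ge2$ be an integer and $\Xi=\mu^{-1}\Z^{n-1}\cap[0,W]^{n-1}$. Fix a nonnegative $F\in C_c^\infty((-1,1)^{n-1})$ equal to $n+2W|x'|^2$ on $[-\frac12,\frac12]^{n-1}$. Fix also a smooth $\zeta$ with values in $[0,1]$, supported in $(-\frac12,\frac12)^{n-1}$ and equal to $1$ on $[-\frac18,\frac18]^{n-1}$. Set
$$F_\mu(x')=F(x')-\sum_{\xi\in\Xi}2W\Big|x'-\frac{\xi}{4W}\Big|^2\zeta\big(\mu(4Wx'-\xi)\big).$$
Then $F_\mu\ge0$ and $\|F_\mu\|_{C^2}\le C$. On the cube with centre $\xi/(4W)$ and half side $1/(32W\mu)$, the function $F_\mu$ is at least $1$ and is affine with gradient $\xi$.

Let $\zeta_1\in C_c^\infty((-L,L))$ be nonnegative and equal to $1$ on $[-3W,3W]$. For $0<\ep\le\ep_0$, with $\ep_0=\ep_0(n,W)<\frac18$ small, define the {\it ridge}
$$g(x)=\ep\,\zeta_1(x_1)F_\mu(x'/\ep).$$
We have $0\le g\le C\ep$, $|\partial_1g|\le C\ep$, $|\nabla g|\le C$ and $|D^2g|\le C/\ep$. The path $\tau g$ shows that
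\begin{equation}\label{ridge}
g\text{ has an exceptional set, in }\intr P\setminus\overline O,\text{ of measure at most }C\ep.
\end{equation}
The graph of $g$ contains a long flat strip for each $\xi\in\Xi$. Let $\ell_\xi$, with gradient $(0,\xi)$, be the affine function describing it.

Put $h=\ep/(32WL\mu^2)$. For $\xi\in\Xi$ and $m\in\Z$ with $|mh|\le2W$, let $c=(mh,\ep\xi/(4W))$ and define a {\it child}, a node with coordinates $(\hat x,\hat z)$, by
\begin{equation}\label{child}
x_1=c_1+h\hat x_n,\qquad x_j=c_j+h\mu\hat x_{j-1}\quad(j\ge2),\qquad z=\ell_\xi(x)+h\hat z.
\end{equation}
Note the cyclic shift of the coordinates. The boxes of the children are pairwise disjoint and lie in the interior of $(P\setminus O)\times[0,1]$. In each of them, the graph of $g$ is given by $\hat z=0$.

Let $\ell=(p,s)\in\Lambda$. There is a unique $\xi\in\Xi$ with $\mu(p'-\xi)\in[1,2)^{n-1}$, and then a unique integer $m$ with $0\le(\ell-\ell_\xi)(c)<p_1h$. Since $(\ell-\ell_\xi)(c)=s+p_1mh+O(\ep)$, we have $|mh|\le2W$. We {\it assign} $\ell$ to the child $(\xi,m)$. In the coordinates \eqref{child}, an affine function has gradient and constant term
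\begin{equation}\label{dual}
\hat p=(\mu(p'-\xi),p_1),\qquad \hat s=(\ell-\ell_\xi)(c)/h.
\end{equation}
So $\ell$ belongs to the cell of the child to which it is assigned. The functions assigned to one child form a convex set.

\subsection*{Iteration}
Start with the given coordinate system, the {\it root}, as generation $0$. Apply the step in the coordinates of each node of generation $k$, with
$$\mu_k=2^{k^2+1},\qquad\ep_k=2^{-k}\ep_0$$
and the corresponding $h_k$. Put $R_Q=\Lambda$ for the root. For a child $Q'$ of $Q$, let $R_{Q'}$ be the part of $R_Q$ assigned to $Q'$, and discard $Q'$ if this set is empty. Thus, for each $k$, the convex sets $R_Q\subset\Lambda_Q$ of generation $k$ partition $\Lambda$. Unless stated otherwise, norms and measures refer to the coordinates of the root.

Let $M_k=\mu_0\cdots\mu_{k-1}$; its logarithm is of order $k^3$. The vertical scale of generation $k$ is $\bar h_k=h_0\cdots h_{k-1}=M_k^{-2+o(1)}$. Each horizontal direction misses the factor $\mu$ in \eqref{child} once in every $n$ steps. Hence all horizontal scales are
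$$\bar h_kM_k^{(n-1)/n+o(1)}=M_k^{-(n+1)/n+o(1)}.$$
A function $g\in C_c^\infty(\intr P)$, given in the coordinates of a node of generation $k$, therefore changes the height in root coordinates by a function of $C^{1,\alpha}$ norm at most
\begin{equation}\label{holder}
\|g\|_{C^2}\,M_k^{-2+(1+\alpha)(n+1)/n+o(1)}=\|g\|_{C^2}\,M_k^{(\alpha-\beta)(n+1)/n+o(1)}.
\end{equation}
Up to a constant factor, the same bound holds for a sum over distinct nodes of one generation, as the supports are disjoint. In particular, {\it the sum of all ridges converges in $C^{1,\alpha}$ for every $\alpha<\beta$.} The gradients in a cell of generation $k$ vary by at most $M_k^{-(n-1)/n+o(1)}$, and the values at the centre of its box by at most $2W\bar h_k$. So the diameters of the cells tend to zero uniformly.

\begin{lemma}\label{L-cells}
The sums $\Sigma_k$ of the measures $|\Lambda_Q|$ over the nodes of generation $k$ are bounded. Consequently, the ridges of all nodes have exceptional sets with finite total measure.
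\end{lemma}

\begin{proof}
A child which is not discarded has $\xi_j>1-2/\mu$ for all $j$. By \eqref{dual}, its cell lies in $\Lambda^+=[\frac12,2W]^n\times[-C,C]$ in the coordinates of the parent. Let $\Lambda_Q^+\supset\Lambda_Q$ be the corresponding enlarged cell of a node $Q$. The enlarged cells of the children of one node have bounded overlap. Indeed, given $\ell$, \eqref{dual} allows boundedly many $\xi$, and $\hat s$ increases by $p_1\ge\frac12$ when $m$ increases by one. It follows that the cells of the grandchildren of one node have bounded overlap as well.

Let $Q$ be of generation $k$ and use its coordinates. Within two steps, each component of the gradient is refined at least once. Hence the cell of a grandchild has diameter at most $C/\mu_k$. It meets the convex set $R_Q\subset\Lambda$, whose $C/\mu_k$-neighbourhood has measure at most $|R_Q|+C/\mu_k$ by Steiner's formula. So the measures of these cells add up to at most $C(|R_Q|+1/\mu_k)$. Returning to the root and summing over $Q$, we get
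$$\Sigma_{k+2}\le C(1+\Sigma_k/\mu_k).$$
Since $\mu_k\to\infty$, the sequence is bounded. By \eqref{ridge}, the total measure of the exceptional sets is at most $C\sum_k\ep_k\Sigma_k<\infty$.
\end{proof}

The set $O$ has not been used so far. A {\it correction} at a node of positive generation is a function $g\in C_c^\infty(O)$, $|g|<1$, in the coordinates of that node. We transfer $\lambda_g$ and the exceptional sets of $g$ to the root by the change of coordinates.

\begin{proposition}\label{P-corr}
Let $U\subset\Lambda$ be open, $\sigma=\pm1$, $\alpha<\beta$, $\delta>0$ and $k_0\ge1$. There are finitely many corrections $g_i$ at distinct nodes of generations at least $k_0$, with exceptional sets $S_i$, such that
$$\Big\|\sum g_i\Big\|_{C^{1,\alpha}}\le\delta,\qquad\Big|\Big\{\sum\lambda_{g_i}\ne\sigma{\bf 1}_U\Big\}\Big|\le\delta,\qquad\Big|\bigcup S_i\setminus U\Big|\le\delta.$$
\end{proposition}

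\begin{proof}
Put $\eta=\delta/(1+|\Lambda|)$ and $\kappa=\eta/(4\sup_k\Sigma_k)$. Call a node {\it thick} if $|R_Q|\ge\kappa|\Lambda_Q|$. In each generation, the sets $R_Q$ of the other nodes have total measure at most $\eta/4$.

The convex subsets of $\Lambda$ of measure at least $\kappa|\Lambda|$ have inradius bounded from below. So there is a finite family of open balls in $\Lambda$ such that each of these sets contains one of them. Apply Lemma~\ref{L-bump} to each ball, with the present $O,\sigma,\eta$. We obtain a finite list of functions, and a number $\vartheta>0$ such that the associated sets $\Pi$ have measure at least $\vartheta|\Lambda|$.

Let $U'\subset U$ be open with $|U'|\ge\eta$. For all large $k$, the sets $R_Q$ of generation $k$ contained in $U'$ have total measure at least $\eta/2$, and the thick nodes account for at least $\eta/4$. At each of these thick nodes place a function from the list whose ball lies in $R_Q$. The resulting sets $\Pi$ are disjoint subsets of $U'$ of total measure at least $\vartheta\eta/4$. By \eqref{holder}, the sum of these corrections is arbitrarily small in $C^{1,\alpha}$ if $k$ is large.

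Start with $U'=U$, remove the closures of the sets $\Pi$, and repeat with a later generation. After at most $4|\Lambda|/(\vartheta\eta)$ rounds, the remaining set has measure less than $\eta$. All the sets $\Pi$ are disjoint, so the associated sets $Z$ have total measure at most $\eta|\Lambda|$. The three estimates follow.
\end{proof}

\section{Domains with prescribed sections}\label{S-dom}
Finitely many trees do not suffice for Theorem~\ref{T-main}, since we also have to reach halfspaces which cut off arbitrarily small parts of the domain. We therefore place infinitely many roots on a nearly convex cap.

\begin{lemma}\label{L-cap}
For a suitable $W=W(n)$ there are a convex function $f\ge0$ on $\R^n$ with $f(0)=0$ and $f(x)\to\infty$ as $|x|\to\infty$, a locally $C^{1,1}$ function $f_0\ge f$, and countably many nodes, called roots, with the following properties.
\begin{enumerate}
\item[{\rm (i)}] Each root has the form $x=c+a(\pm\hat x_1,\hat x')$, $z=\ell_c(x)+ab\hat z$, with $\ell_c$ affine, $b\in\{\frac12,\frac14,\dots\}$ and $a=b^{1/\beta}/(2L)$. There are $O(b^{-1}a^{1-n})$ roots with a given $b$.
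\item[{\rm (ii)}] The boxes of the roots lie in a bounded set and have disjoint projections to $\R^n$. In each box, the graph of $f_0$ is given by $\hat z=0$.
\item[{\rm (iii)}] Almost every $\ell=(p,s)$ with $|p|<1$ and $0<\max(\ell-f)\le1$ belongs to the cell of some root.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero dyadic rational $u\in(-1,1)$ is an odd multiple of a unique $b=b(u)\in\{\frac12,\frac14,\dots\}$. Since $\beta<1$, the series
$$\psi(q)=\tfrac12q^2+\sum_ub(u)^{1/\beta}\big(|q-u|-|u|\big)$$
converges. Summing the jumps of $\psi'$, we find $\Gamma\ge1$ such that the subgradients of $\psi$ vary by at most $\Gamma|I|$ in the interior of any dyadic interval $I\subset[-1,1]$. The Legendre transform $\varphi$ of $\psi$ is convex, nonnegative, of class $C^{1,1}$, and $\varphi(0)=0$. It is affine with slope $u$ on the interval $\partial\psi(u)$, which has length $2b(u)^{1/\beta}$. These intervals are disjoint; let $y_u$ be their midpoints. Put $f(x)=\varphi(x_1)+\frac12|x'|^2$.

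For each $u$, with $b=b(u)$ and $a$ as in (i), take the centres $c=(y_u,c')$ with $c'\in a\Z^{n-1}\cap[-3,3]^{n-1}$. Choose the sign $(-1)^{c_2/a}$ in (i), and let
$$\ell_c(x)=f(c)+na^2+(u,c')\cdot(x-c).$$
Let $\zeta\ge0$ be smooth, equal to $1$ on $P$ and supported in $(-2L,2L)\times(-\frac12,\frac12)^{n-1}$. Set
$$f_0(x)=f(x)+\sum_c\zeta\Big(\frac{x-c}a\Big)\Big(na^2-\frac12|x'-c'|^2\Big).$$
The summands are nonnegative, with disjoint supports and uniformly bounded second derivatives, and $f_0=\ell_c$ on $c+aP$. This gives (i) and (ii).

For (iii), assume that $p_1$ is not dyadic. Let $\delta=\max(\ell-f)=s+\psi(p_1)+\frac12|p'|^2$ and $K=32\Gamma+2n$. Choose a dyadic $b\le\frac18$ with $Kb^2\le\delta<4Kb^2$. In the interior of the dyadic interval of length $8b$ containing $p_1$ there is a point $u$ with $b(u)=b$ and $2b\le|p_1-u|\le4b$. We have
$$(\ell-f)(y_u,x')=\delta-e-\tfrac12|x'-p'|^2,$$
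where $e=\psi(p_1)-\psi(u)-y_u(p_1-u)\in[0,32\Gamma b^2]$. This expression vanishes at $x'=p'-(\tau,\dots,\tau)$ for some $\tau$ with $2b\le\tau\le\min\{\sqrt{8K}\,b,\sqrt2\}$. Choose a centre $c=(y_u,c')$ with $|c_j-x_j|\le a$ for $j\ge2$ whose sign is that of $p_1-u$. In the coordinates of this root, $\ell$ has gradient $(|p_1-u|,p'-c')/b$. As $a\le b$, all its components lie in $[1,\sqrt{8K}+1]$. The constant term has modulus
$$\frac{|(\ell-f)(c)-na^2|}{ab}\le\frac{na(\tau+a)+na^2}{ab}\le n(\sqrt{8K}+2).$$
Since $K$ depends only on $n$, we may take $W=n(\sqrt{8K}+2)$.
\end{proof}

\subsection*{The initial domain}
By scaling, we assume $R=\frac1{10}$ in Theorem~\ref{T-main}. Choose $X,Y\ge1$ such that the boxes of all roots lie in $\{|x|<X,\ |z|<Y\}$ and $f_0\le Y$ for $|x|\le2X$. Put $c_0=1/(8Y)$ and $t_0=-2+c_0/4$.

An {\it axis} is a pair $(y,e)$ with $|y|=2$ and $|e|=1$ such that the ray from $y$ in direction $e$ passes at distance less than $\frac1{20}$ from the origin. For each $(v,t)$ with $t_0\le t\le0$ there is an axis with
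\begin{equation}\label{axis}
y\cdot v<t<(y+c_0e)\cdot v.
\end{equation}
Indeed, take $y$ with $y\cdot v$ slightly below $t$ and let $e$ point from $y$ to $v/40$. By compactness, finitely many axes suffice, and $v\cdot e$ can be kept bounded away from zero. Since $d\ge3$, a small perturbation makes their lines pairwise disjoint.

For each of these axes, identify $e^\perp$ with $\R^n$ and introduce the chart
$$G(x,z)=y+wx+2c_0ze,$$
where the width $w>0$ is small. Near its first intersection with the ray, the unit ball is given in this chart by $z\ge f_1(x)$, $|x|\le2X$, with $f_1$ smooth and $f_1>Y$. Let $K$ be the union of the closed unit ball and the disjoint {\it spikes}
$$G(\{|x|\le2X,\ f(x)\le z\le f_1(x)\}).$$
A point of a spike has the form $y'=c-\tau e+O(w)$ with $|c|<\frac1{20}$ and $0<\tau\le2$. Hence
\begin{equation}\label{spike}
y'\cdot v<\tfrac1{10}\quad\text{whenever }v\cdot e\ge0.
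\end{equation}

\begin{lemma}\label{L-cover}
If $w$ is small, then almost every $H_{v,t}$ with $t\le0$ which meets $K$ equals $G(\{z\le\ell\})$ for one of the charts and some $\ell$ in the cell of a root.
\end{lemma}

\begin{proof}
We may assume that the interior of $H=H_{v,t}$ meets $K$. We claim that it meets a spike for which $y+c_0e\notin H$ and $v\cdot e$ is bounded from below by a positive constant independent of $w$. For $t\ge t_0$ this is \eqref{axis}. For $t<t_0$, the halfspace misses the unit ball, so its interior contains a point $y'$ of some spike. The above form of $y'$ gives $v\cdot e\ge\frac12$, and $|y+c_0e|\le2-c_0/2<|t|$. This proves the claim.

In the chart of this spike, $H=\{z\le\ell\}$ with $\max(\ell-f)>0$, $s<\frac12$ and $|p|=O(w)$. Since $\max_x(p\cdot x-f(x))\to0$ as $p\to0$, Lemma~\ref{L-cap}(iii) applies.
\end{proof}

Take the shell $\{\frac14\le|y|\le1\}$, drill a thin radial tunnel through it and round off the two edges. The result is diffeomorphic to a ball. Join to its inner sphere, by a thin tube, a small copy of $D$ lying in $\{\frac18<|y|<\frac14\}$. Both operations are done away from the spikes of $K$ and of $\frac14K$. Finally, in each {\it outer} chart $G$ and each {\it inner} chart $\frac14G$, replace the boundary $z=f_1$ by $z=\zeta f_0+(1-\zeta)f_1$. Here $\zeta$ is smooth with values in $[0,1]$, equals $1$ for $|x|\le X$ and is supported in $\{|x|<2X\}$.

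We obtain a $C^{1,1}$ domain $A_0\subset K\cap\{|y|>\frac18\}$ diffeomorphic to $D$. It lies above the graph in the outer charts and below it in the inner charts. If $v$ is the inner unit normal at a boundary point $y'$, then
\begin{equation}\label{normal}
y'\in\tfrac14K\quad\text{or}\quad y'\cdot v<\tfrac13.
\end{equation}
This follows from \eqref{spike} on the outer spikes, and it is clear on the unit sphere and along the tunnel.

In every chart, grow the tree of Section~\ref{S-tree} from every root. For a ridge or correction $g$ and a halfspace $H$ define, in the coordinates of the node carrying $g$,
$$\Delta_g(H)=\begin{cases}\lambda_g(\ell)&\text{if the chart is outer and }H=\{z\le\ell\},\\
(-1)^d\lambda_g(\ell)&\text{if the chart is inner and }H=\{z\ge\ell\},\\
0&\text{otherwise.}\end{cases}$$
By Lemma~\ref{L-MV} and its mirror image, this is the change of the Euler characteristic of the section by $H$ caused by adding $g$. Let $\Omega$ be the set of halfspaces which have the form $\{z\le\ell\}$ in an outer chart, or $\{z\ge\ell\}$ in an inner chart, with $\ell$ in the cell of a root.

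\begin{lemma}\label{L-out}
For almost all $H\notin\Omega$ we have $\chi(A_0\cap H)=\Phi(H)$. For each ridge or correction $g$ we have $\Delta_g=0$ almost everywhere outside $\Omega$.
\end{lemma}

\begin{proof}
The ridge of a root is nonnegative, and the boxes of its descendants lie above the graph of $f_0\ge f$. So the graphs of $0$ and $g$ over $\spt g$ lie in a spike of $K$ (outer chart) or of $\frac14K$ (inner chart). If both lie strictly on the same side of $\partial H$, then $\{g\le\ell\}=\{0\le\ell\}$ and $\Delta_g(H)=0$.

Apply Lemma~\ref{L-cover} to $H=H_{v,t}$ if $t\le0$, and to $H_{-v,-4t}$ if $t>0$. For almost all $H\notin\Omega$, two cases remain. In the first, $H\cap K=\emptyset$ and $t<-1$, and the assertions are clear.

In the second, $\frac14K\subset\intr H$, and then $t>|t_0|/4>\frac13$ by \eqref{axis}. Here $\Delta_g(H)=0$ in the inner charts, and also in the outer charts by \eqref{spike}. By \eqref{normal}, no boundary point of $A_0$ outside $\intr H$ has inner normal $v$. So there is a smooth vector field near $A_0\setminus\intr H$ which decreases $y\cdot v$ and points into $A_0$ along $\partial A_0$. Its flow deforms $A_0$ onto $A_0\cap H$. Thus $\chi(A_0\cap H)=\chi(D)=\Phi(H)$.
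\end{proof}

A set $S$ of affine functions, given in the coordinates of a root with parameters $a,b$, corresponds to a set of halfspaces of measure at most $Cab^{n+1}|S|$. By Lemma~\ref{L-cap}(i),
$$\sum_{\text{roots}}ab^{n+1}\le C\sum_bb^{n-(n-2)/\beta}=C\sum_bb^{2/(n-1)}<\infty.$$
So $\Omega$ has finite measure. Moreover, by Lemma~\ref{L-cells} and the Borel-Cantelli lemma, almost every hyperplane is exceptional for only finitely many ridges.

The ridges of one tree have a sum of $C^{1,\alpha}$ norm $O(ba^{-\alpha})$ in the chart, which tends to zero with $b$ when $\alpha<\beta$. Different trees have disjoint supports. Hence the sum of all ridges is of class $C^{1,\alpha}$ for all $\alpha<\beta$.

\subsection*{Sections of the limit}
The hyperplanes which matter are tangent to the limit surface, so transversality is not available. We use instead the following result. A nonempty compact subset of an ENR is {\it cell-like} if it is contractible in each of its neighbourhoods.

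\begin{theorem}[Lacher \cite{La69}]\label{T-La}
Let $\Psi$ be a continuous map of a compact ENR onto a compact subset $X$ of a Euclidean space. If all fibres of $\Psi$ are cell-like, then $X$ is an ENR and $\Psi$ is a homotopy equivalence.
\end{theorem}

\begin{proposition}\label{P-lim}
Let corrections be given, at most one at each node, such that almost every hyperplane is exceptional for only finitely many of them. Let $A$ arise from $A_0$ by adding all ridges and these corrections to the boundary graphs. Then, for almost all $H$, the set $A\cap H$ is an ENR and
$$\chi(A\cap H)=\chi(A_0\cap H)+\sum_g\Delta_g(H),$$
where the sum over all ridges and corrections has finitely many nonzero terms.
\end{proposition}

\begin{proof}
List all nodes as $Q_1,Q_2,\dots$, with parents preceding their children. Then $\diam Q_m\to0$, and for $j>m$ the box $Q_j$ lies in $\intr Q_m$ or is disjoint from $Q_m$. Let $A_m$ be the $C^{1,1}$ domain obtained by adding the functions of the first $m$ nodes. The set $A_{m-1}\cap Q_m$ is one half of $Q_m$, and $A$ agrees with $A_m$ outside $\bigcup_{j>m}Q_j$. The boundary graphs converge uniformly.

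Almost every $H=H_{v,t}$ has the following properties:
\begin{enumerate}
\item[(a)] $\partial H$ is transversal to every $\partial A_m$, and is the graph of a nonconstant function in the coordinates of every node;
\item[(b)] for some $N$, $\partial H$ is not exceptional for any function of the nodes $Q_m$, $m>N$;
\item[(c)] $t\ne\min\{y\cdot v:\,y\in A\cap Q_m\}$ for all $m$.
\end{enumerate}
Put $X_m=A_m\cap H$. By (a), this is a compact topological manifold with boundary, and Lemma~\ref{L-MV} gives the asserted formula for $X_m$, with the sum over the first $m$ nodes. By (b) and Lemma~\ref{L-iso}, the terms of the nodes with $m>N$ vanish. It remains to compare $X_N$ with $A\cap H$.

For $m>N$, Lemma~\ref{L-iso} yields a diffeomorphism $\Theta_m$ supported in $\intr Q_m$ with $\Theta_m(X_{m-1})=X_m$. Let $\Psi_m=\Theta_m\circ\dots\circ\Theta_{N+1}$, and let $\Psi_N$ be the identity. Every $\Theta_j$ with $j\ge m$ preserves $Q_m$ and its complement. Hence the maps $\Psi_m|X_N$ converge uniformly to a map $\Psi:X_N\to A\cap H$, and
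\begin{equation}\label{trap}
\Psi(x)\in\intr Q_m\ \Longrightarrow\ \Psi_{m-1}(x)\in Q_m\ \Longrightarrow\ \Psi(x)\in Q_m.
\end{equation}

Let $y\in A\cap H$. If, for some $m\ge N$, the point $y$ lies in no $Q_j$ with $j>m$, then $y\in X_m$, and by \eqref{trap} its fibre is the single point $\Psi_m^{-1}(y)$. Otherwise $y$ lies in the interiors of an infinite nested sequence of boxes $Q_{m_i}$, $m_i>N$, and \eqref{trap} shows that its fibre is the decreasing intersection
$$\bigcap_i\Psi_{m_i-1}^{-1}(X_{m_i-1}\cap Q_{m_i}).$$
Each set $X_{m_i-1}\cap Q_{m_i}$ is compact and convex. It is also nonempty. Indeed, otherwise $X_j\cap Q_{m_i}=\emptyset$ for all $j\ge m_i$, so $A\cap Q_{m_i}$ misses $\intr H$; as it contains $y\in H$, this contradicts (c). Thus the fibre is a decreasing intersection of nonempty compact contractible sets. Each of its neighbourhoods contains one of them, so it is cell-like. Theorem~\ref{T-La} completes the proof.
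\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
The function
$$E_0(H)=\Phi(H)-\chi(A_0\cap H)-\sum_{g\text{ a ridge}}\Delta_g(H)$$
is measurable and integer-valued almost everywhere. By Lemma~\ref{L-out} it vanishes almost everywhere outside $\Omega$. Fix $\alpha_j\uparrow\beta$. We choose inductively finite groups of corrections, and we let $E_j$ be $E_{j-1}$ minus the sum of the $\Delta_g$ in the $j$th group. By Lemma~\ref{L-out}, each $E_j$ again vanishes almost everywhere outside $\Omega$. Let $m_j$ be the measure of $\{E_j\neq0\}$.

Suppose that $E_{j-1}$ is given. The set $\Omega$ has finite measure and is a countable union of cells of roots. By truncation and outer regularity, there are finitely many open sets $U_i$, each within one such cell, and signs $\sigma_i$ with two properties. First, $E_{j-1}=\sum\sigma_i{\bf 1}_{U_i}$ outside a set of measure $2^{-j-1}$. Second, $\bigcup U_i$ has measure at most $m_{j-1}+2^{-j-1}$. Apply Proposition~\ref{P-corr} successively to the sets $U_i$, with small $\delta$, with generations not used before, and with the sign $\sigma_i$ in outer charts and $(-1)^d\sigma_i$ in inner charts. We get a group of corrections such that
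\begin{enumerate}
\item[(1)] its sum has $C^{1,\alpha_j}$ norm at most $2^{-j}$ in each chart;
\item[(2)] $m_j\le2^{-j}$;
\item[(3)] the halfspaces whose boundaries are exceptional for a member of the group have measure at most $2(m_{j-1}+2^{-j})$.
\end{enumerate}

Add all ridges and all groups to $A_0$. By (1), the result is a domain $A$ of class $C^{1,\alpha}$ for every $\alpha<\beta$. Only graphs have been changed, within the boxes of the roots, so $A$ is $C^1$-diffeomorphic to $D$ and lies in $\{|y|>\frac18\}$. By (2), (3) and the Borel-Cantelli lemma, Proposition~\ref{P-lim} applies. It gives $\Phi(H)-\chi(A\cap H)=\lim_jE_j(H)$ for almost all $H$, and this limit vanishes almost everywhere by (2).
\end{proof}

\section{Kinematic formula for H\"older domains}\label{S-kin}

\begin{lemma}\label{L-sard}
Let $A$ be a $C^1$ domain whose unit normal has modulus of continuity $o(r^\beta)$. Let $M$ be the boundary of another such domain, or a flat of dimension $k\in\{1,\dots,n\}$. Then $\gamma M$ is transversal to $\partial A$ for almost all motions $\gamma$.
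\end{lemma}

\begin{proof}
Let $\omega=\omega(r)=o(r^\beta)$ be a common modulus of continuity with $\omega\ge r$. Cover $\partial A$ by $O(r^{-n})$ pieces of diameter $r$. In the first case do the same for $M$, and consider the motions making two given pieces tangent. The rotation must align their normals up to $O(\omega)$, a condition of measure $O(\omega^n)$. The translation is then confined to a box with $n$ sides $O(r)$ and one side $O(r\omega)$. Summing over all pairs of pieces, we get the bound $C\omega^dr^{2-d}$, which tends to zero.

In the second case, the $k$-flats tangent to one piece have directions in a set of measure $O(\omega^k)$, and for each direction their positions have measure $O(r^{d-k-1}\cdot r\omega)$. The total is at most $C\omega^{k+1}r^{1-k}\le C\omega^dr^{2-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-kin}(i)]
Write $A=\{\rho\le0\}$ with $\rho$ constant outside a compact set. Let $\rho_\tau$ be its convolution with a fixed even mollifier at scale $\tau$, and $A_\tau=\{\rho_\tau\le0\}$. Then $\rho_\tau\to\rho$ in $C^1$ and
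$$|\rho_\tau-\rho|\le C\tau^{1+\alpha},\qquad|\partial_\tau\rho_\tau|\le C\tau^\alpha,\qquad|D^2\rho_\tau|\le C\tau^{\alpha-1}.$$
So, for small $\tau$, the smooth hypersurface $\partial A_\tau$ has bounded area, normal speed $O(\tau^\alpha)$ and curvatures $O(\tau^{\alpha-1})$. Let $\nu_\tau$ be its outer normal. Define $B_\tau$ in the same way and put $M_\tau=\partial B_\tau$. We treat simultaneously the case where $B=B_\tau=M_\tau$ is a flat of dimension between $1$ and $n$; the other flats are trivial. Put
$$\epsilon=1+\alpha+n(\alpha-1)=d(\alpha-\beta)>0.$$
We claim that, for a bounded set $\mathcal G$ of motions and small $\tau_0$,
\begin{equation}\label{rate}
\int_{\mathcal G}|\chi(A\cap\gamma B)-\chi(A_{\tau_0}\cap\gamma B_{\tau_0})|\,d\gamma\le C\tau_0^{\epsilon}.
\end{equation}

Let $\mathcal W$ be the manifold of all $(\tau,x,y,\nu,\vartheta)$ such that $0<\tau\le\tau_0$, $x\in\partial A_\tau$, $\nu$ is a unit normal of $M_\tau$ at $y$, and $\vartheta\in SO(d)$ maps $\nu$ to $\nu_\tau(x)$. It has the dimension of the motion group. Let $\Gamma$ send such a point to the motion with rotation part $\vartheta$ which maps $y$ to $x$. Then $\Gamma^{-1}(\gamma)$ lists the tangencies of $\partial A_\tau$ and $\gamma M_\tau$. For $\gamma\in\mathcal G$, only bounded $y$ occur.

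Up to a constant, the pull-back of $d\gamma$ is the exterior product of the components of $dx-\vartheta\,dy$ and of the skew matrix $d\vartheta\,\vartheta^{-1}$. Use an orthonormal frame containing $\nu_\tau(x)$. The normal component of $dx-\vartheta\,dy$ is $O(\tau^\alpha)\,d\tau$, so all other factors can be evaluated at fixed $\tau$. The $n$ components of
$$d\vartheta\,\vartheta^{-1}\nu_\tau=d\nu_\tau-\vartheta\,d\nu$$
are combinations of $dx$ and $dy$ (and of $d\nu$, for a flat) with coefficients $O(\tau^{\alpha-1})$. The tangential components of $dx-\vartheta\,dy$ have bounded coefficients. The remaining factors give the invariant volume form on the set of admissible rotations, a copy of $SO(n)$. The area formula now yields
$$\int_{\mathcal G}\#\Gamma^{-1}(\gamma)\,d\gamma\le C\int_0^{\tau_0}\tau^{\alpha+n(\alpha-1)}\,d\tau=C\tau_0^\epsilon.$$

By Lemma~\ref{L-sard} and the stability of transversal intersections, for almost all $\gamma$ the set $A\cap\gamma B$ is homeomorphic to $A_\tau\cap\gamma B_\tau$ for all small $\tau$. The topological type of the latter set changes only at tangencies. By Sard's theorem we may assume that $\gamma$ is a regular value of $\Gamma$ and that no tangency occurs at $\tau_0$. Near a tangency, parametrize $\gamma M_\tau$ smoothly in $\tau$, and let $u_\tau$ be the restriction of $\rho_\tau$ to it. The equations $u_\tau=0$, $du_\tau=0$ define $\mathcal W$ regularly when $\gamma$ varies, and their linearization at fixed $\gamma$ is block triangular. So regularity of $\gamma$ means that $\partial_\tau u_\tau\ne0$ and that the Hessian of $u_\tau$ is nondegenerate. By Morse theory, each tangency changes the Euler characteristic by at most one. This proves \eqref{rate}.

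In particular, the integrands in \eqref{crofton} and \eqref{pkf} are integrable, and the integrals are the limits of those for $A_\tau$ and $B_\tau$. Both formulas hold for the smooth domains, so it remains to prove the convergence of the normal cycles.

Let $\varphi$ be a smooth $n$-form on $\rd\times\sph$. By Rumin's lemma \cite{Ru94}, whose use for variations of valuations is due to Bernig and Br\"ocker \cite{BB07}, there are smooth forms $\xi,\eta$ with $d(\varphi+\theta\wedge\xi)=\theta\wedge\eta$. Under the map $(\tau,x)\mapsto(x,\nu_\tau(x))$, $x\in\partial A_\tau$, the form $\theta$ pulls back to $O(\tau^\alpha)\,d\tau$. At fixed $\tau$, the pull-back of $\eta$ is $O(\tau^{n(\alpha-1)})$ times the area form. Normal cycles annihilate $\theta\wedge\xi$, so Stokes' theorem gives
$$|N_{A_\tau}(\varphi)-N_{A_{\tau'}}(\varphi)|\le C(\varphi)\tau^\epsilon,\qquad0<\tau'<\tau.$$
Hence the limit $N_A^*$ exists. Given a second defining function, interpolate linearly between the two mollifications at the same scale $\tau$. The zero sets stay within $O(\tau^{1+\alpha})$ of $\partial A$, where both functions are $O(\tau^{1+\alpha})$. So the normal speed is $O(\tau^{1+\alpha})$, and the same argument bounds the difference of the two values by $C(\varphi)\tau^\epsilon$.
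\end{proof}

At the critical exponent we use lacunary sums, as in the work of Baer and Jerison \cite{BJ15} on Hessian determinants.

\begin{proof}[Proof of Theorem~\ref{T-kin}(ii)]
It suffices to treat $\alpha=\beta$. For $g\in C^\infty_c(\R^n)$ put $J(g)=\int g\det D^2g$. This is the diagonal of the multilinear form
$$(g_0,\dots,g_n)\mapsto\int g_0\,{\mathcal D}(D^2g_1,\dots,D^2g_n),$$
where $\mathcal D$ is the mixed discriminant. Integration by parts shows that the form is symmetric. So the first variation of $J$ is $(n+1)\det D^2g$, and $J(w)\ne0$ for some $w\in C_c^\infty((0,1)^n)$. Differentiating $J(g(c\,\cdot))=c^nJ(g)$ at $c=1$, we get $(n+1)\int(x\cdot\nabla g)\det D^2g=nJ(g)$. Now integrate \eqref{morse} first in $s$, using that the signs add up to zero, and then in $p$:
\begin{equation}\label{mean}
\int\lambda_g=-\int(g-x\cdot\nabla g)\det D^2g=-\frac{J(g)}{n+1}.
\end{equation}

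Let $\mathcal X$ be the closure of $C_c^\infty((0,1)^n)$ in $C^{1,\beta}(\R^n)$. We show that $J$ is unbounded on the smooth functions in the unit ball of $\mathcal X$. For $q$ a power of two, set
$$w_q(x)=q^{-1-\beta}\sum_{k\in\{0,\dots,q-1\}^n}w(qx-k).$$
Since $(1+\beta)(n+1)=2n$, we have $J(w_q)=J(w)$. Let $g$ be fixed and smooth. By symmetry, a term of $J(g+w_q)$ containing $w_q$ exactly $j$ times, $1\le j\le n$, can be written with one undifferentiated factor $w_q$. It is therefore $O(q^{j(1-\beta)-2})$, which tends to zero. Hence $J(g+w_q)\to J(g)+J(w)$. For rapidly increasing $q_i$, the functional $J$ is thus unbounded on the sums $w_{q_1}+\dots+w_{q_m}$. These sums are bounded in $C^{1,\beta}$, because $\sum_q\min\{q^{-\beta},rq^{1-\beta}\}\le Cr^\beta$.

The gradient of any $g\in\mathcal X$ has modulus of continuity $o(r^\beta)$. By the covering argument of Lemma~\ref{L-sard}, $\lambda_g$ is defined almost everywhere. If $g_i\to g$ in $\mathcal X$, then $\lambda_{g_i}\to\lambda_g$ almost everywhere by the stability of transversality. So $g\mapsto\int|\lambda_g|$ is lower semicontinuous, by Fatou's lemma. If it were finite on $\mathcal X$, Baire's theorem would make it bounded on some ball, which we may take to have a smooth centre $g_0$. By \eqref{mean}, $J$ would be bounded on the smooth functions in this ball. But $J(u)$ is the leading coefficient of the polynomial $c\mapsto J(g_0+cu)$, so $J$ would be bounded on the smooth functions in the unit ball, a contradiction.

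Thus $\int|\lambda_g|=\infty$ for some $g\in\mathcal X$, and after scaling we may assume that $|g|<1$. Insert the graph of $g$ into a flat part of the boundary of a large smooth convex body, and call the result $A$. By Lemma~\ref{L-MV}, $\chi(A\cap H)$ is not integrable over the halfspaces whose boundaries meet $A$. Let $B$ be a smooth convex body which coincides with a halfspace in a sufficiently large ball centred on its boundary. On a suitable bounded set of motions we have $A\cap\gamma B=A\cap H_\gamma$ for a halfspace $H_\gamma$, and the image of $d\gamma$ under $\gamma\mapsto H_\gamma$ dominates a positive multiple of the measure on the halfspaces just mentioned. Hence $\chi(A\cap\gamma B)$, which is defined almost everywhere by Lemma~\ref{L-sard}, is not integrable.
\end{proof}

\end{document}
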